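\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs,a4wide}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TD}{\mathbb{T}^d}
\newcommand{\TT}{\mathbb{T}^2}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\act}{\mathscr{A}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\De}{\mathrm{d}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fr}{\penalty-20\null\hfill$\blacksquare$}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{The pressure in the incompressible Schr\"odinger problem:\\ Sobolev regularity and a counterexample to Brenier's conjecture}
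\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The incompressible Schr\"odinger problem, or Br\"odinger problem, is the entropic version of Brenier's least action principle for the Euler equations. The role of the Schr\"odinger potentials is played there by the \emph{pressure}, which was known to be a distribution for positive noise and a function of bounded variation for zero noise. We prove, on the flat torus of any dimension, that the pressure is a Sobolev function of the space variable, with a weighted $L^2$ estimate for its gradient that is uniform in the noise. Furthermore:
\begin{itemize}
\item[-] we identify the optimizers: their bridges are Feynman-Kac bridges for positive noise, and almost every trajectory solves Newton's equation for zero noise;
\item[-] we disprove Brenier's semiconcavity conjecture in every dimension $d\geq2$, by constructing a minimizing flow with bounded velocities whose pressure is continuous on no open set. The same flow shows that the exponent $2$ in our estimate is optimal.
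\end{itemize}
\end{abstract}

\tableofcontents

\section{Introduction and statement of the main results}\label{sec:intro}

Schr\"odinger's problem consists in finding, among the laws on path space with given initial and final marginals, the closest one to Brownian motion in relative entropy \cite{Leo14}. Its fine analysis rests on a structural fact: the optimal density is the product of a function of the initial point and a function of the final point. In other words, the Lagrange multipliers of the constraints are functions, and they can be differentiated and estimated. Conforti and Tamanini \cite{CT21} used this structure to express the derivative of the optimal value with respect to the time horizon through a conserved energy, and to describe the short- and long-time regimes. For two marginals, regularity estimates that are uniform in the noise are now available as well \cite{GK26}.

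The picture is very different when a marginal is imposed at every time. The basic example is the incompressible problem of Arnaudon, Cruzeiro, L\'eonard and Zambrini \cite{ACLZ}. It is to Brenier's model of ideal fluids \cite{Bre89} what Schr\"odinger's problem is to optimal transport, and it underlies the computation of that model by Sinkhorn's algorithm \cite{BCN19}. The multiplier is now the pressure, and its regularity is the central question, both with and without noise. We approach this question through the variations behind the conservation of energy, namely changes of the time variable, which we take to second order. We obtain:
\begin{itemize}
\item Sobolev regularity of the pressure, with an estimate that is uniform in the noise and includes Brenier's model.
\item The analogue of Schr\"odinger's product formula on every interior time interval when the noise is positive, and Newton's law along almost every trajectory when it vanishes.
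\item A large family of explicit pressures for Brenier's model. It contains discontinuous functions, so that the semiconcavity conjecture of \cite{Bre13} is false.
\end{itemize}

\subsection{The incompressible Schr\"odinger problem}

Let $\mm$ be the Lebesgue measure on $\TD=\R^d/\mathbb Z^d$ and $(X_t)$ the canonical process on $C([0,1];\TD)$. For a probability $Q$ on this space, $Q_t$ is the law of $X_t$ and $Q_{0,1}$ that of $(X_0,X_1)$. For $T>0$ let $R^T$ be the law of $(X_0+\sqrt T B_t)_{t\in[0,1]}$, where $X_0\sim\mm$ and $B$ is an independent Brownian motion. By scaling, $T$ can be read either as the noise or as the time horizon. With $\cH$ the relative entropy, set
\[
\act_T(Q):=T\,\cH(Q\,|\,R^T)\quad\text{if }T>0,\qquad \act_0(Q):=\frac12\bbE_Q\int_0^1|\dot X_t|^2\,\De t .
\]
Given $T\geq0$ and a probability $\gamma$ on $\TD\times\TD$ with both marginals equal to $\mm$, we study
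\begin{equation}\label{IP}\tag{ISP}
\inf\Big\{\act_T(Q)\,:\,Q_{0,1}=\gamma,\ \ Q_t=\mm\ \text{ for all }t\in[0,1]\Big\}.
\end{equation}

\paragraph{Assumption on $\gamma$.} We only require that
\begin{equation}\label{hyp}\tag{H}
T=0,\qquad\text{or}\qquad T>0\ \text{ and }\ \cH(\gamma\,|\,\mm\otimes\mm)<\infty .
\end{equation}
This is exactly the condition for \eqref{IP} to be finite. A minimizer then exists, and it is unique if $T>0$, see \cite{Bre89,ACLZ}.

\paragraph{The Benamou-Brenier formulation.} Label each particle by its starting point $a$. A \emph{flow} is a weakly continuous curve $(\sigma_t)_{t\in[0,1]}$ of probabilities on $\TD_a\times\TD_x$, together with a Borel field $b(t,x,a)\in\R^d$, such that
\begin{equation}\label{eq:flow}
\partial_t\sigma+\dive(b\sigma)=\frac T2\Delta\sigma,\qquad \sigma_0=(\mathrm{id},\mathrm{id})_\#\mm,\qquad\sigma_1=\gamma,\qquad \act(\sigma):=\frac12\int|b|^2\De\sigma<\infty .
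\end{equation}
Here $\De\sigma=\De\sigma_t\De t$, and $\nabla,\dive,\Delta$ always act on $x$. The flow has \emph{density} $\rho$ if the $x$-marginal of $\sigma_t$ is $\rho(t,\cdot)\mm$, and it is \emph{incompressible} if $\rho=1$. As recalled in Section \ref{sec:prelim}, \eqref{IP} is equivalent to the minimization of $\act$ among incompressible flows, $\sigma_t$ being the law of $(X_0,X_t)$. The drift splits as $b=c+w$ into a current and an osmotic velocity, which satisfy
\begin{equation}\label{eq:cw}
\partial_t\sigma+\dive(c\sigma)=0,\qquad w\sigma=\frac T2\nabla\sigma .
\end{equation}
In particular $w=0$ if $T=0$. We write $U:=(c,w)\in\R^{2d}$.

\paragraph{The energy.} Along an optimal flow the quantity
\begin{equation}\label{eq:energy}
\frac12\int\big(|c|^2-|w|^2\big)\,\De\sigma_t
\end{equation}
is a.e.\ constant in $t$. It is the counterpart of the energy of \cite{CT21}. Our estimates involve the local quantity obtained by adding the two terms instead of subtracting them. Denoting by $\langle\,\cdot\,\rangle$ the average over the labels, that is, the conditional expectation given $(t,x)$ under $\sigma$, we call
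\[
E(t,x):=\big\langle|c|^2+|w|^2\big\rangle
\]
the \emph{energy density}. It is integrable on $I_\tau\times\TD$ for all $\tau\in(0,1/2)$, where $I_\tau:=[\tau,1-\tau]$.

\paragraph{The pressure without noise.} For $T=0$, Brenier proved in \cite{Bre93} that the incompressibility constraint has a unique multiplier $p$, up to functions of time, and in \cite{Bre99} that $\nabla p$ is a locally finite measure. Ambrosio and Figalli \cite{AF08} improved this to
\begin{equation}\label{eq:AF}
p\in L^2_{loc}\big((0,1);BV(\TD)\big),
\end{equation}
which, as far as we know, has remained the best result. They showed in \cite{AF09} that almost every trajectory locally minimizes the action associated with $p$. However, \eqref{eq:AF} allows $\nabla p$ to have a singular part, so that it gives no meaning to Newton's equation $\ddot X=-\nabla p(t,X)$. This difficulty motivated \cite{FM11}, where the potential is assumed to be Sobolev. In \cite{Bre13} Brenier exhibited a pressure that is semiconcave in $x$ and has a kink, and he conjectured that semiconcavity always holds. This would imply that $p(t,\cdot)$ is Lipschitz and that its Hessian is a measure.

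\paragraph{The pressure with noise.} For $T>0$, formal considerations give an optimizer of the form
\begin{equation}\label{eq:formal}
P=F(X_0,X_1)\exp\Big(\frac1T\int_0^1p(t,X_t)\,\De t\Big)R^T ,
\end{equation}
and the equations of motion in \cite{ACLZ} are derived for regular solutions of this type. Baradat \cite{Bar20} constructed $p$ as a distribution. Baradat and L\'eonard \cite{BL20} obtained a version of \eqref{eq:formal} with an abstract additive functional in place of the integral. The small-noise limit is studied in \cite{BM20}. To our knowledge, it was not known whether $p$ is a function, or even a measure.

\paragraph{Organization of the paper.} The next three subsections contain the statements. Section \ref{sec:prelim} recalls the tools we borrow and introduces two ways of deforming a flow. The theorems are proved in Section \ref{sec:proofs}.

\subsection{Sobolev regularity of the pressure}

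Let us say that $Q$ is a \emph{competitor with compression $\varphi$} if $Q_{0,1}=\gamma$ and $Q_t=(1+\varphi(t,\cdot))\mm$ for all $t$, where $\varphi$ is bounded and vanishes for $t$ close to $0$ and to $1$.

\begin{theorem}[Sobolev regularity]\label{thm:sobolev}
Let $d\geq1$ and assume \eqref{hyp}. There exists a unique function $p\in L^1_{loc}((0,1);W^{1,1}(\TD))$ with zero mean in $x$ such that the following hold for every minimizer $P$ of \eqref{IP}.
\begin{itemize}
\item[(i)] Every competitor $Q$ with compression $\varphi$ satisfies
\begin{equation}\label{eq:multiplier}
\act_T(Q)\geq\act_T(P)+\iint p\,\varphi\,\De\mm\De t .
\end{equation}
Any distribution satisfying \eqref{eq:multiplier} for all competitors with smooth compression has the same spatial gradient as $p$.
\item[(ii)] The flow of $P$ solves, in the sense of distributions,
\begin{equation}\label{eq:momentum}
\partial_t\langle c\rangle+\dive\langle c\otimes c-w\otimes w\rangle+\nabla p=0 .
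\end{equation}
\item[(iii)] For all $\tau\in(0,1/2)$ there is a constant $C$, depending only on $d$ and $\tau$, such that
\begin{equation}\label{eq:main}
\int_{I_\tau}\!\int\Big(\frac{|\nabla p|^2}{1+E}+|\nabla p|\Big)\De\mm\De t\leq C\big(1+\act_T(P)\big).
\end{equation}
\end{itemize}
If $T=0$, then moreover $p\in L^2_{loc}((0,1);W^{1,1}(\TD))$.
\end{theorem}

By (i), $p$ is the pressure of Brenier if $T=0$ and that of Baradat if $T>0$. Thus the singular part of the gradient in \eqref{eq:AF} always vanishes, and $p\in L^2_{loc}((0,1);H^1(\TD))$ whenever $E$ is bounded.

Shifts of the optimal flow in time and space already appear in \cite{Bre99,AF08}, where they are combined with almost optimal dual variables to bound difference quotients of $p$; see also \cite{San18}. We do not use the dual problem. We average the shifts, and deduce from minimality that the velocity $U$ is a Sobolev function with respect to the possibly singular measure $\sigma$, in the spirit of \cite{BBS97}. The derivatives in \eqref{eq:momentum} can then be moved onto $U$.

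\subsection{Structure of the optimizers}

Since $P$ and $R^T$ have uniform marginals, $p$ and $\nabla p$ can now be integrated along paths.

\begin{theorem}[Feynman-Kac formula and Newton's law]\label{thm:structure}
Assume \eqref{hyp}, let $P$ be a minimizer of \eqref{IP} and $p$ the pressure.
\begin{itemize}
\item[(i)] Let $T>0$ and $0<r<s<1$. There is a function $F\geq0$, measurable with respect to $(X_t)_{t\notin(r,s)}$, such that
\begin{equation}\label{eq:FK}
P=F\,\exp\Big(\frac1T\int_r^sp(t,X_t)\,\De t\Big)R^T .
\end{equation}
Thus, given the path outside $(r,s)$, the law of the path inside is the Brownian bridge from $X_r$ to $X_s$, weighted by the above exponential and normalized.
\item[(ii)] Let $T=0$. Then $P$-a.e.\ path is of class $W^{2,1}_{loc}$ on $(0,1)$, hence $C^1$, and solves
\begin{equation}\label{eq:newton}
\ddot X_t=-\nabla p(t,X_t)\qquad\text{for a.e.\ }t\in(0,1).
\end{equation}
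Consequently the law $f_t$ of $(X_t,\dot X_t)$ is a distributional solution of the kinetic Euler equation $\partial_tf+v\cdot\nabla_xf-\nabla p\cdot\nabla_vf=0$.
\end{itemize}
\end{theorem}

\begin{remark}
{\rm Both theorems are interior in time. We do not prove that $p$ is integrable up to $t=0$ and $t=1$, which is why \eqref{eq:FK} replaces \eqref{eq:formal}. We also leave open whether $p$ is smooth for $T>0$, and whether the weight in \eqref{eq:main} can be dropped.\fr}
\end{remark}

\subsection{Failure of semiconcavity and short-time behavior of the pressure}

We turn to the opposite question of how irregular the pressure can be. The answer comes from a family of stationary minimizers, parametrized by functions whose Laplacian is bounded from below.

\begin{theorem}[A family of explicit pressures]\label{thm:family}
Let $T=0$, $d\geq2$ and $A>0$. Let $u:\TT\to[0,A]$ be a Borel function with $\Delta u\geq-A$ in the sense of distributions, and let
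\begin{equation}\label{eq:lambda}
0<\lambda\leq e^{-2A}\min\big\{1/2,\pi/\sqrt A\big\}.
\end{equation}
Then there are a coupling $\gamma$ and a minimizer of \eqref{IP}, concentrated on $\lambda e^A$-Lipschitz paths, whose pressure is, up to an additive constant,
\[
p(t,x)=-\frac{\lambda^2}{2}\,e^{2u(x_1,x_2)} .
\]
\end{theorem}

\begin{cor}[Counterexample to Brenier's conjecture]\label{cor:counter}
Let $T=0$ and $d\geq2$. There is a coupling $\gamma$ admitting a minimizer with bounded energy density, whose pressure $p$ does not depend on time and has the following properties on every non-empty open subset of $\TD$:
\begin{itemize}
\item[(i)] $p$ does not agree a.e.\ with a continuous function, and in particular it is not semiconcave;
\item[(ii)] the distributional Hessian of $p$ is not a locally finite measure;
\item[(iii)] $\nabla p$ belongs to $L^2$, but not to $L^q$ for any $q>2$.
\end{itemize}
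\end{cor}

The construction combines two classical facts of mechanics. In two dimensions, the microcanonical measure of an energy level lying above the potential has a uniform spatial marginal, whatever the potential is. This gives incompressibility. By Maupertuis' principle, the orbits of that level are geodesics of a conformal metric. Their minimality is therefore governed by the Gauss curvature, which involves only $\Delta u$ and not the full Hessian.

\begin{remark}
{\rm The datum in Corollary \ref{cor:counter} is a coupling, as in \cite{Bre89,AF09}, or equivalently a pair of measure-preserving maps. We do not claim that one of the two maps can be taken to be the identity.\fr}
\end{remark}

The counterexample also limits the estimates for the entropic problem that can be uniform in $T$. Given $\gamma$, let $\gamma^T$ be the law of $(X_0,X_1+\sqrt TB_1)$, where $(X_0,X_1)\sim\gamma$ is independent of $B$.

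\begin{cor}[Short-time behavior of the pressure]\label{cor:short}
Let $\gamma$ be as in Corollary \ref{cor:counter} and let $p^T$ be the pressure of \eqref{IP} with noise $T>0$ and datum $\gamma^T$. The right-hand side of \eqref{eq:main} is bounded in $T$. Nevertheless, for every non-empty open $O\subset(0,1)\times\TD$ and every $q>2$,
\[
\lim_{T\to0}\|\nabla p^T\|_{L^q(O)}=+\infty,\qquad\lim_{T\to0}|\nabla^2p^T|(O)=+\infty,
\]
where $|\cdot|(O)\in[0,+\infty]$ denotes the total variation on $O$.
\end{cor}

\section{Preliminaries}\label{sec:prelim}

From now on $C$ denotes a constant that depends only on $d$ and $\tau$ and may change from line to line. We write $z=(t,x)$, and $\int_J\cdots\De\sigma$ stands for the integral over $\{t\in J\}$. No derivative in $a$ occurs in \eqref{eq:cw}, so these equations hold for a.e.\ label and can be tested against functions that are only bounded and Borel in $a$.

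\paragraph{Flows and path measures.} We use the following two standard facts, valid for all $T\geq0$.
\begin{itemize}
\item[(a)] If $Q_{0,1}=\gamma$ and $\act_T(Q)<\infty$, then $\De X_t=\beta_t\De t+\sqrt T\De B_t$ under $Q$, for an adapted drift with $\act_T(Q)=\frac12\bbE_Q\int_0^1|\beta_t|^2\De t$, see \cite{Fol86,Leo12}. By It\^o's formula and Jensen's inequality, the laws $\sigma_t$ of $(X_0,X_t)$ and the field $b(t,X_t,X_0):=\bbE_Q[\beta_t\,|\,X_0,X_t]$ form a flow with $\act(\sigma)\leq\act_T(Q)$. We call it the flow of $Q$.
\item[(b)] For every flow $\sigma$ there is a law $Q$ under which $(X_0,X_t)\sim\sigma_t$ for all $t$, and such that $\act_T(Q)\leq\act(\sigma)$. This is the superposition principle \cite{Tre16} for the process $(X_0,X_t)$, followed if $T>0$ by the bound of the entropy by the energy of the drift \cite{Fol86,Leh13}.
\end{itemize}
It follows that the flow $\sigma$ of a minimizer $P$ minimizes $\act$ among incompressible flows, and that $\act(\sigma)=\act_T(P)$. Convex combinations of flows are taken in the variables $(\sigma,b\sigma)$, in which $\act$ is convex.

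\paragraph{Entropy production.} Let $T>0$, let $\sigma$ be a flow and set $H_t:=\cH(\sigma_t\,|\,\mm\otimes\mm)\geq0$. If $\mathsf h_t$ denotes the heat kernel of $\Delta/2$ on $\TD$, fact (b) gives, for $t>0$,
\[
TH_t\leq\act(\sigma)+T\log\|\mathsf h_{Tt}\|_\infty\leq\act(\sigma)+\frac{C_d}{t},\qquad C_d:=\sup_{s>0}\,s\log\|\mathsf h_s\|_\infty<\infty .
\]
F\"ollmer's entropy production formula \cite{Fol86,CCGL23}, applied to each label, states that the field $w$ in \eqref{eq:cw} exists, is square integrable away from $t=0$, and satisfies
\begin{equation}\label{eq:follmer}
\frac12\int_{[r,s]}|b|^2\De\sigma=\frac12\int_{[r,s]}|U|^2\De\sigma+\frac T2(H_s-H_r),\qquad0<r<s\leq1 .
\end{equation}
This has two consequences, both trivial when $T=0$. First,
\begin{equation}\label{eq:Ubound}
\int_{[r,1]}|U|^2\De\sigma\leq3\act(\sigma)+\frac{C_d}{r}.
\end{equation}
Second, let $J\subset(0,1)$ be a compact interval. Let $(\tilde\sigma,\tilde U)$ be a weakly continuous solution of \eqref{eq:cw} that agrees with $(\sigma,U)$ for $t\notin J$, with $\tilde U$ square integrable on $J$. Then $\tilde\sigma$ is a flow with drift $\tilde c+\tilde w$, and since the entropies at the endpoints of $J$ are unchanged,
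\begin{equation}\label{eq:difference}
\act(\tilde\sigma)-\act(\sigma)=\frac12\int_J|\tilde U|^2\De\tilde\sigma-\frac12\int_J|U|^2\De\sigma .
\end{equation}

\paragraph{Shifts in time and space.} Fix $\tau\in(0,1/2)$, put $J:=I_{\tau/4}$ and choose a smooth function $\zeta$ with values in $[0,1]$, equal to $1$ on $I_{\tau/2}$ and supported in the interior of $J$. Fix $\delta_0\in(0,\tau/4]$ with $\delta_0\|\zeta'\|_\infty\leq1/2$. For $k=(h,y)\in\R\times\R^d$ with $|k|\leq\delta_0$, the map $\vartheta(t):=t-h\zeta(t)$ is a diffeomorphism of $[0,1]$ preserving $J$. Given a flow $\sigma$, let $\sigma^k_t$ be the image of $\sigma_{\vartheta(t)}$ under $x\mapsto x+\zeta(t)y$, and set
\[
c^k(t,x+\zeta(t)y,a):=\vartheta'(t)\,c(\vartheta(t),x,a)+\zeta'(t)y,\qquad w^k(t,x+\zeta(t)y,a):=w(\vartheta(t),x,a).
\]
By the chain rule $(\sigma^k,U^k)$ solves \eqref{eq:cw}, so that $\sigma^k$ is a flow. For $t\in I_{\tau/2}$, the pair $(\sigma^k,U^k)$ is just the translate of $(\sigma,U)$ by $k$ in the variable $z$.

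\begin{lemma}\label{lem:shift}
Let $\sigma$ be a flow, $0<\delta\leq\delta_0$, and $\eta$ an even probability density supported in the closed ball $B_\delta\subset\R^{1+d}$. Define $\bar\sigma$ and a Borel field $\bar U$ by
\[
\bar\sigma:=\int\sigma^k\,\eta(k)\De k,\qquad\bar U\bar\sigma:=\int U^k\sigma^k\,\eta(k)\De k .
\]
Then $\bar\sigma$ is a flow and
\begin{equation}\label{eq:shift}
\act(\bar\sigma)+\frac12\int\!\!\int_{I_\tau}\big|U(z,a)-\bar U(z+k,a)\big|^2\De\sigma\,\eta(k)\De k\leq\act(\sigma)+C\big(1+\act(\sigma)\big)\delta^2 .
\end{equation}
If $\sigma$ has density $1+\varphi$ with $\varphi=0$ for $t\notin I_\tau$, then $\bar\sigma$ has density $1+\varphi*\eta$.
\end{lemma}

\begin{proof}
A change of the time variable gives
\begin{equation}\label{eq:shiftaction}
\int_J|U^k|^2\De\sigma^k=\int_J\frac{|\vartheta'c+\zeta'y|^2+|w|^2}{\vartheta'}\,\De\sigma ,
\end{equation}
where $\vartheta'$ and $\zeta'$ are evaluated at $\vartheta^{-1}(t)$. The integrand on the right is a polynomial of degree two in $U$, with coefficients that are smooth in $(t,k)$. By \eqref{eq:Ubound} and \eqref{eq:difference}, the function $k\mapsto\act(\sigma^k)$ is thus smooth, with second derivatives bounded by $C(1+\act(\sigma))$. As $\eta$ is even,
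\begin{equation}\label{eq:taylor}
\int\act(\sigma^k)\,\eta(k)\De k\leq\act(\sigma)+C\big(1+\act(\sigma)\big)\delta^2 .
\end{equation}
The equations \eqref{eq:cw} are linear in $(\sigma,U\sigma)$, so $(\bar\sigma,\bar U)$ solves them. Under the measure $\De\sigma^k\eta(k)\De k$ restricted to $J$, the field $\bar U$ is the conditional expectation of $U^k$ given $(z,a)$. Hence $\bar\sigma$ is a flow and, again by \eqref{eq:difference},
\[
\int\act(\sigma^k)\,\eta(k)\De k=\act(\bar\sigma)+\frac12\int\!\!\int_J|U^k-\bar U|^2\De\sigma^k\,\eta(k)\De k .
\]
We restrict the inner integral to $I_\tau+h\subset I_{\tau/2}$, where $\sigma^k$ is a translate of $\sigma$, and use \eqref{eq:taylor} to get \eqref{eq:shift}.

Finally, the density of $\sigma^k$ is $1+\varphi(z-\zeta(t)k)$. This equals $1+\varphi(z-k)$: for $t\in I_{\tau/2}$ because $\zeta=1$, and for the other times because both are equal to $1$. Averaging in $k$ proves the last claim.
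\end{proof}

Formula \eqref{eq:shiftaction} holds for any $\zeta\in C_c^\infty((0,1))$, with $J$ containing its support and $k$ small. If $\sigma$ is optimal, the derivative in $h$ at $k=0$ must vanish, that is, $\int\zeta'(|c|^2-|w|^2)\De\sigma=0$. This proves the conservation of \eqref{eq:energy}.

\paragraph{Changes of the space variable.} Let $\Psi^\ve(t,\cdot)$ be diffeomorphisms of $\TD$, jointly smooth in $(\ve,t,x)$ and equal to the identity if $\ve=0$ or if $t$ lies outside a compact interval $J\subset(0,1)$. Denote by $\Psi^\ve\sigma$ the curve obtained from a flow $\sigma$ by pushing the variable $x$ forward.

\begin{lemma}\label{lem:diffeo}
The curve $\Psi^\ve\sigma$ is a flow, and $\ve\mapsto\act(\Psi^\ve\sigma)$ is smooth. If $\sigma$ is incompressible and $\psi:=\partial_\ve\Psi^\ve|_{\ve=0}$, then
\begin{equation}\label{eq:force}
\frac{\De}{\De\ve}\act(\Psi^\ve\sigma)\Big|_{\ve=0}=\cF(\psi):=\int\Big(c\cdot(\partial_t+c\cdot\nabla)\psi-w\cdot(w\cdot\nabla)\psi\Big)\De\sigma .
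\end{equation}
\end{lemma}

\begin{proof}
By the chain rule and the change of variables formula, $\Psi^\ve\sigma$ solves \eqref{eq:cw} with the fields
\[
\tilde c\circ\Psi^\ve=\partial_t\Psi^\ve+D\Psi^\ve c,\qquad\tilde w\circ\Psi^\ve=(D\Psi^\ve)^{-\top}\Big(w-\frac T2\nabla\log\det D\Psi^\ve\Big).
\]
The first two claims follow from \eqref{eq:difference}, and the derivative at $\ve=0$ is $\cF(\psi)-\frac T2\int w\cdot\nabla\dive\psi\,\De\sigma$. By \eqref{eq:cw} the last integral is a multiple of $\int\Delta\dive\psi\,\De\sigma$, which vanishes when the density is $1$.
\end{proof}

The same formulas show that $\sigma\mapsto\Psi^\ve\sigma$ commutes with convex combinations.

\paragraph{Two facts about surfaces and planar functions.} Klingenberg's lemma \cite[Chapter 5]{CE75} states that on a closed surface with Gauss curvature at most $A>0$ and injectivity radius $\iota$, either $\iota\geq\pi/\sqrt A$ or there is a closed geodesic of length $2\iota$. Demengel's theorem \cite{Dem84} states that a function on an open subset of $\R^2$ whose Hessian is a locally finite measure agrees a.e.\ with a continuous function.

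\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:sobolev}}

In this subsection $\sigma$ is the flow of a minimizer $P$, and $\Lambda:=1+\act(\sigma)$. For a vector $V$ we denote by $[V]_M$ its projection onto the closed ball of radius $M$ centered at the origin. This map is $1$-Lipschitz. The first of two preparatory lemmas approximates the velocity by smooth fields whose derivatives stay bounded in $L^2(\sigma)$.

\begin{lemma}\label{lem:approx}
For every $\delta\in(0,\delta_0]$ there is a bounded Borel field $U_\delta=(c_\delta,w_\delta)$ on $\{t\in I_\tau\}$, smooth in $z$ with bounded derivatives, such that
\begin{equation}\label{eq:approx}
\int_{I_\tau}\Big(\frac{|U-U_\delta|^2}{\delta^2}+|\nabla_zU_\delta|^2\Big)\De\sigma\leq C\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:shift} with $\eta$ the uniform density on $B_\delta$. The flow $\bar\sigma$ is incompressible, so $\act(\bar\sigma)\geq\act(\sigma)$ and the double integral in \eqref{eq:shift} is at most $C\Lambda\delta^2$. Choose $M$ so large that $\int_{I_\tau}|U-[U]_M|^2\De\sigma\leq\delta^2$, and put $V:=[\bar U]_M$. Then
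\begin{equation}\label{eq:V}
\int_{I_\tau}\!\int\big|V(z+k,a)-U(z,a)\big|^2\eta(k)\De k\,\De\sigma\leq C\Lambda\delta^2 .
\end{equation}
Let $\varrho$ be a smooth probability density supported in $B_\delta$ with $\varrho+\delta|\nabla_k\varrho|\leq C\eta$, and define
\[
U_\delta(z,a):=\int V(z+k,a)\,\varrho(k)\De k .
\]
Since $V$ is bounded, $U_\delta$ has the required smoothness. From $\int\varrho=1$ and $\int\nabla_k\varrho=0$ we get, at every point,
\[
\begin{split}
U_\delta(z,a)-U(z,a)&=\int\big(V(z+k,a)-U(z,a)\big)\varrho(k)\De k,\\
\nabla_zU_\delta(z,a)&=-\int\big(V(z+k,a)-U(z,a)\big)\otimes\nabla_k\varrho(k)\De k .
\end{split}
\]
The Cauchy-Schwarz inequality and \eqref{eq:V} give \eqref{eq:approx}.
\end{proof}

The second lemma shows that the distribution $\cF$ defined in \eqref{eq:force} is a function.

\begin{lemma}\label{lem:force}
For every smooth vector field $\psi(t,x)$ supported in $(\tau,1-\tau)\times\TD$,
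\begin{equation}\label{eq:forcebound}
|\cF(\psi)|^2\leq C\Lambda\iint|\psi|^2(1+E)\,\De\mm\De t .
\end{equation}
\end{lemma}

\begin{proof}
All integrals below are over $\{t\in I_\tau\}$. By \eqref{eq:approx}, along a sequence $\delta\to0$ we have $U_\delta\to U$ strongly and $|\nabla_zU_\delta|\rightharpoonup G$ weakly in $L^2(\sigma)$, for some $G\geq0$ with $\int G^2\De\sigma\leq C\Lambda$.

We begin with the current velocity. Testing the continuity equation with $c_\delta\cdot\psi$ gives
\[
\int c_\delta\cdot(\partial_t+c\cdot\nabla)\psi\,\De\sigma=-\int\psi\cdot(\partial_t+c\cdot\nabla)c_\delta\,\De\sigma .
\]
The right-hand side is bounded in absolute value by $\int|\psi|(1+|c|)|\nabla_zU_\delta|\De\sigma$. As $c\in L^2(\sigma)$, in the limit we find
\begin{equation}\label{eq:cterm}
\Big|\int c\cdot(\partial_t+c\cdot\nabla)\psi\,\De\sigma\Big|\leq\int|\psi|(1+|c|)\,G\,\De\sigma .
\end{equation}

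Suppose now that $T>0$. By the second equation in \eqref{eq:cw},
\begin{equation}\label{eq:ibp}
\int Y\cdot w\,\De\sigma=-\frac T2\int\dive Y\,\De\sigma
\end{equation}
for every bounded field $Y$ that is Lipschitz in $x$, uniformly in $(t,a)$. Lipschitz fields are allowed because $\sigma$ is absolutely continuous. Fix $M$ and let $W:=[w_\delta]_M$. Then $|\nabla W|\leq|\nabla_zU_\delta|$, and $W\to[w]_M$ in $L^q(\sigma)$ for all finite $q$. The choice $Y=|W|^2W$ in \eqref{eq:ibp} yields
\[
\int|W|^2W\cdot w\,\De\sigma\leq CT\int|W|^2|\nabla_zU_\delta|\,\De\sigma .
\]
Letting $\delta\to0$ and using $[w]_M\cdot w\geq|[w]_M|^2$, we obtain $\int|[w]_M|^4\De\sigma\leq CT\int|[w]_M|^2G\,\De\sigma$. By the Cauchy-Schwarz inequality and monotone convergence as $M\to\infty$,
\begin{equation}\label{eq:L4}
\int\frac{|w|^4}{T^2}\,\De\sigma\leq C\Lambda .
\end{equation}
Next we take $Y=(W\cdot\psi)W$, whose divergence is $W\cdot(W\cdot\nabla)\psi+\psi\cdot(W\cdot\nabla)W+(W\cdot\psi)\dive W$. This gives
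\[
\Big|\int W\cdot(W\cdot\nabla)\psi\,\De\sigma\Big|\leq C\int|\psi|\Big(|W||\nabla_zU_\delta|+\frac{|W|^2|w|}{T}\Big)\De\sigma .
\]
Letting first $\delta\to0$ and then $M\to\infty$,
\begin{equation}\label{eq:wterm}
\Big|\int w\cdot(w\cdot\nabla)\psi\,\De\sigma\Big|\leq C\int|\psi||w|\Big(G+\frac{|w|^2}{T}\Big)\De\sigma .
\end{equation}

Combining \eqref{eq:cterm} and, if $T>0$, \eqref{eq:L4} and \eqref{eq:wterm}, the Cauchy-Schwarz inequality gives $|\cF(\psi)|^2\leq C\Lambda\int|\psi|^2(1+|U|^2)\De\sigma$. This is \eqref{eq:forcebound}, because $\sigma$ is incompressible.
\end{proof}

The passage from the momentum equation to \eqref{eq:multiplier} by convexity and Moser's construction follows \cite{Bre93,Bar20}.

\begin{proof}[Proof of Theorem \ref{thm:sobolev}]
By Lemma \ref{lem:force}, applied for every $\tau$, and the Riesz representation theorem, there is a field $g$ on $(0,1)\times\TD$ such that
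\[
\cF(\psi)=\iint g\cdot\psi\,\De\mm\De t,\qquad\int_{I_\tau}\!\int\frac{|g|^2}{1+E}\,\De\mm\De t\leq C\Lambda .
\]
By \eqref{eq:Ubound} and the Cauchy-Schwarz inequality, we also have $\int_{I_\tau}\int|g|\,\De\mm\De t\leq C\Lambda$.

If $\dive\psi=0$, the diffeomorphisms $\Psi^\ve(t,\cdot)$ generated by $\psi(t,\cdot)$ preserve $\mm$. Minimality and Lemma \ref{lem:diffeo} then give $\cF(\psi)=0$. Hence, for a.e.\ $t$, the field $g(t,\cdot)$ is orthogonal to all smooth divergence-free fields, constants included. Expanding in Fourier series we see that $g=\nabla p$, where $p:=\Delta^{-1}\dive g$ has zero mean. The operator $\Delta^{-1}\dive$ is a convolution with an integrable kernel, so $p\in L^1_{loc}((0,1);W^{1,1}(\TD))$. This proves \eqref{eq:main}, and the identity $\cF(\psi)=\iint\nabla p\cdot\psi$ is \eqref{eq:momentum}. If $T=0$, conservation of energy gives $\int E(t,\cdot)\De\mm=2\act_0(P)$ for a.e.\ $t$. Therefore
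\[
\|\nabla p(t,\cdot)\|_{L^1}^2\leq\big(1+2\act_0(P)\big)\int\frac{|\nabla p|^2}{1+E}(t,\cdot)\,\De\mm,
\]
and $p\in L^2_{loc}((0,1);W^{1,1}(\TD))$.

It remains to prove (i), which also shows that $p$ is unique and independent of $P$. Let $\varphi\in C_c^\infty((0,1)\times\TD)$ have zero mean in $x$, put $\psi:=-\nabla\Delta^{-1}\varphi$, and for small $|\ve|$ solve
\[
\partial_\ve\Psi^\ve=\frac{\psi}{1+\ve\varphi}(t,\Psi^\ve),\qquad\Psi^0(t,x)=x .
\]
Since $\partial_\ve(1+\ve\varphi)+\dive\psi=0$, the map $\Psi^\ve(t,\cdot)$ sends $\mm$ to $(1+\ve\varphi(t,\cdot))\mm$. Let $\Phi^\ve(t,\cdot)$ be its inverse. As $\cF(\psi)=\iint p\varphi$, Lemma \ref{lem:diffeo} gives
\begin{equation}\label{eq:moser}
\act(\Psi^\ve\sigma)=\act(\sigma)+\ve\iint p\varphi+O(\ve^2),\qquad\act(\Phi^\ve\sigma)=\act(\sigma)-\ve\iint p\varphi+O(\ve^2).
\end{equation}
If $\sigma'$ is any flow with density $1+\varphi$, then $\Phi^\ve((1-\ve)\sigma+\ve\sigma')$ is incompressible for small $\ve>0$. By minimality and convexity,
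\[
\act(\sigma)\leq(1-\ve)\act(\Phi^\ve\sigma)+\ve\act(\Phi^\ve\sigma')=\act(\sigma)+\ve\Big(\act(\sigma')-\act(\sigma)-\iint p\varphi\Big)+O(\ve^2),
\]
whence
\begin{equation}\label{eq:multflow}
\act(\sigma')\geq\act(\sigma)+\iint p\varphi .
\end{equation}
Now let $Q$ be a competitor of finite action, whose compression $\varphi$ is merely bounded and vanishes for $t\notin I_\tau$. Apply Lemma \ref{lem:shift} to the flow of $Q$, with a smooth $\eta$ supported in $B_\delta$, and then \eqref{eq:multflow} to the averaged flow. We get
\[
\act_T(Q)+C\big(1+\act_T(Q)\big)\delta^2\geq\act_T(P)+\iint p\,(\varphi*\eta).
\]
As $p$ is locally integrable and $\varphi$ is bounded, \eqref{eq:multiplier} follows by letting $\delta\to0$.

Finally, suppose that a distribution $\tilde p$ satisfies \eqref{eq:multiplier} for smooth compressions. By fact (b) of Section \ref{sec:prelim}, $\act(\Psi^\ve\sigma)\geq\act(\sigma)+\ve\tilde p(\varphi)$ for small $\ve$ of either sign. Comparing with \eqref{eq:moser}, $\tilde p(\varphi)=\iint p\varphi$ for all test functions with zero mean in $x$. Thus $\nabla\tilde p=\nabla p$.
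\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}

Inequality \eqref{eq:multiplier} allows variations that violate incompressibility, provided their marginals stay bounded. Both parts of the theorem are the resulting Euler-Lagrange equations.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
(i) Write $R=R^T$, let $\cG$ be the $\sigma$-algebra generated by $(X_t)_{t\notin(r,s)}$, and set
\[
Z:=\frac{\De P}{\De R},\qquad Z_\cG:=\bbE_R[Z\,|\,\cG],\qquad S:=\frac1T\int_r^sp(t,X_t)\,\De t .
\]
The variable $S$ is integrable under every law whose marginals have uniformly bounded densities. If such a law $Q$ agrees with $P$ on $\cG$, it is a competitor, and \eqref{eq:multiplier} reads
\begin{equation}\label{eq:gibbs}
\cH(Q\,|\,R)-\cH(P\,|\,R)\geq\bbE_Q[S]-\bbE_P[S].
\end{equation}

We first show that $\{Z>0\}=\{Z_\cG>0\}$ up to $R$-null sets. The inclusion $\subset$ always holds. For the other one, fix $M$ and let $Q:=Z'R$, where
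\[
Z':=Z\one_{\{Z_\cG>M\}}+Z_\cG\one_{\{Z_\cG\leq M\}}\leq Z+M .
\]
This law agrees with $P$ on $\cG$, has finite entropy and satisfies $Q_t\leq(1+M)\mm$. By \eqref{eq:gibbs} the quotients
\[
\frac1\ve\Big(\cH\big((1-\ve)P+\ve Q\,|\,R\big)-\cH(P\,|\,R)\Big),\qquad\ve\in(0,1],
\]
are bounded from below. They are integrals with respect to $R$ of difference quotients of the convex function $x\log x$. These integrands decrease as $\ve\downarrow0$, are integrable for $\ve=1$, and tend to $-\infty$ on $\{Z=0,\,Z'>0\}$. By monotone convergence this set is $R$-null. Letting $M\to\infty$ proves the claim.

Next, let $Y$ be bounded with $\bbE_P[Y\,|\,\cG]=0$. We apply \eqref{eq:gibbs} to $Q=(1+\ve Y)P$, for small $\ve$ of either sign. Since $\log Z\in L^1(P)$, we can differentiate at $\ve=0$ and obtain $\bbE_P[Y(\log Z-S)]=0$. As $Y$ is arbitrary, $\log Z-S$ agrees $P$-a.s.\ with a finite $\cG$-measurable variable $L$. Thus $Z=e^{L+S}$ holds $R$-a.e.\ on $\{Z>0\}$, and by the first step \eqref{eq:FK} holds with $F=e^L\one_{\{Z_\cG>0\}}$. The description of the conditional law follows from the Markov property of $R$.

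(ii) Let $\Gamma$ be a Borel set of paths and $\chi\in C_c^\infty((0,1);\R^d)$. The law of $X+\ve\one_\Gamma(X)\chi$ under $P$ is a competitor, since its marginals are at most $2\mm$. By \eqref{eq:multiplier},
\[
\bbE_P\Big[\one_\Gamma\int_0^1\Big(\ve\dot X_t\cdot\dot\chi_t+\frac{\ve^2}2|\dot\chi_t|^2\Big)\De t\Big]\geq\bbE_P\Big[\one_\Gamma\int_0^1\big(p(t,X_t+\ve\chi_t)-p(t,X_t)\big)\De t\Big].
\]
By Theorem \ref{thm:sobolev}, the quotients $\ve^{-1}(p(t,x+\ve\chi_t)-p(t,x))$ converge to $\nabla p\cdot\chi$ strongly in $L^1(\De t\otimes\mm)$. Since $P_t=\mm$, we can divide by $\ve$ and let $\ve\to0$ from both sides, which gives
\[
\bbE_P\Big[\one_\Gamma\int_0^1\big(\dot X_t\cdot\dot\chi_t-\nabla p(t,X_t)\cdot\chi_t\big)\De t\Big]=0 .
\]
As $\Gamma$ is arbitrary, the inner integral vanishes $P$-a.s. Moreover $t\mapsto\nabla p(t,X_t)$ is $P$-a.s.\ locally integrable. Letting $\chi$ range over a countable family that is $C^1$-dense among the test functions supported in each $I_{1/n}$, we obtain \eqref{eq:newton}. The kinetic equation follows by differentiating $\bbE_P[\phi(X_t,\dot X_t)]$ for $\phi\in C^1_c(\TD\times\R^d)$.
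\end{proof}

\subsection{Proof of Theorem \ref{thm:family} and of its corollaries}

The geometric input is a lower bound for the injectivity radius that does not involve any modulus of continuity of the conformal factor.

\begin{lemma}\label{lem:inj}
Let $u\in C^\infty(\TT)$ satisfy $0\leq u\leq A$ and $\Delta u\geq-A$. Then the injectivity radius $\iota$ of the metric $e^{2u}|\De x|^2$ is at least $\min\{1/2,\pi/\sqrt A\}$.
\end{lemma}

\begin{proof}
The Gauss curvature is $-e^{-2u}\Delta u\leq A$. If the claim fails, Klingenberg's lemma provides a closed geodesic of length $2\iota<1$. It is simple, because a self-intersection would produce a geodesic loop of length at most $\iota$, whereas geodesics of that length are minimizing. Since $u\geq0$, its Euclidean length is at most $2\iota<1$. It therefore lifts to a simple closed curve in $\R^2$, which bounds a disc $D$ of Euclidean area at most $\iota^2/\pi$. By the Gauss-Bonnet formula,
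\[
2\pi=-\int_D\Delta u\,\De x\leq\frac{A\iota^2}{\pi},
\]
contradicting $\iota<\pi/\sqrt A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Assume first that $d=2$ and that $u$ is smooth. Put $\xi:=\lambda e^u$, $n_\theta:=(\cos\theta,\sin\theta)$ and $n_\theta^\perp:=(-\sin\theta,\cos\theta)$. On $\TT\times(\R/2\pi\mathbb Z)$ consider the system
\begin{equation}\label{eq:ode}
\dot x=\xi(x)\,n_\theta,\qquad\dot\theta=\nabla\xi(x)\cdot n_\theta^\perp .
\end{equation}
Its divergence in $(x,\theta)$ is $\nabla\xi\cdot n_\theta-\nabla\xi\cdot n_\theta=0$. Hence, if the initial condition is uniformly distributed, the law $P$ of $(x_t)_{t\in[0,1]}$ satisfies $P_t=\mm$ for all $t$. It is concentrated on $\lambda e^A$-Lipschitz paths, and
\begin{equation}\label{eq:actionP}
\act_0(P)=\frac12\int\xi^2\,\De\mm .
\end{equation}
By \eqref{eq:ode}, the Euclidean curvature of each trajectory is $\dot\theta/\xi=\nabla u\cdot n_\theta^\perp$. This is the equation of unparametrized geodesics of $e^{2u}|\De x|^2$. The length of a trajectory in this metric is $\lambda\int_0^1e^{2u(x_t)}\De t\leq\lambda e^{2A}$, so by \eqref{eq:lambda} and Lemma \ref{lem:inj} all trajectories are length minimizing. If $\mathsf d_\xi$ is the distance of the metric $\xi^2|\De x|^2$, we thus have $\mathsf d_\xi(x_0,x_1)=\int_0^1\xi^2(x_t)\De t$, and
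\begin{equation}\label{eq:distP}
\int\mathsf d_\xi\,\De P_{0,1}=\int\xi^2\,\De\mm .
\end{equation}
On the other hand, every absolutely continuous path satisfies
\begin{equation}\label{eq:calibration}
\frac12\int_0^1\big(|\dot X_t|^2+\xi^2(X_t)\big)\De t\geq\int_0^1\xi(X_t)|\dot X_t|\,\De t\geq\mathsf d_\xi(X_0,X_1).
\end{equation}

Now let $u$ be as in the statement, still with $d=2$, and $\xi:=\lambda e^u$. The mollifications $u_j$ of $u$ satisfy the same two bounds, and $\xi_j:=\lambda e^{u_j}\to\xi$ in $L^2$. Let $P^j$ be the corresponding laws. They are concentrated on a fixed compact set of paths, so a subsequence converges weakly to some $P$. This law has uniform marginals and is concentrated on $\lambda e^A$-Lipschitz paths. By \eqref{eq:actionP} and lower semicontinuity, $\act_0(P)\leq\frac12\int\xi^2\De\mm$.

We set $\gamma:=P_{0,1}$. The functions $\mathsf d_{\xi_j}$ are uniformly Lipschitz and $P^j_{0,1}\rightharpoonup\gamma$, so \eqref{eq:distP} gives
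\[
\lim_{j\to\infty}\int\mathsf d_{\xi_j}\,\De\gamma=\int\xi^2\,\De\mm .
\]
Let $Q$ be a competitor for $\gamma$ with compression $\varphi$. We integrate \eqref{eq:calibration}, written for $\xi_j$, with respect to $Q$:
\[
\act_0(Q)+\frac12\iint\xi_j^2(1+\varphi)\,\De\mm\De t\geq\int\mathsf d_{\xi_j}\,\De\gamma .
\]
Since $\varphi$ is bounded, we can let $j\to\infty$ and find
\[
\act_0(Q)\geq\frac12\int\xi^2\De\mm-\frac12\iint\xi^2\varphi\,\De\mm\De t\geq\act_0(P)-\frac12\iint\xi^2\varphi\,\De\mm\De t .
\]
The case $\varphi=0$ shows that $P$ is a minimizer. By Theorem \ref{thm:sobolev}-(i), its pressure is $-\xi^2/2$ up to a constant.

If $d>2$, take the product of $P$ with the law of a constant path uniformly distributed in $\mathbb T^{d-2}$. The projection of a competitor onto the first two coordinates is a planar competitor whose action is not larger. Hence the last inequality is still valid, and we conclude in the same way.
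\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:counter}]
Let $\mathsf g$ solve $\Delta\mathsf g=\delta_0-1$ on $\TT$, normalized so that $\mathsf g\leq0$. This function is integrable and tends to $-\infty$ at the origin. Given a dense sequence $(y_j)_{j\geq1}$ in $\TT$, define
\[
v:=\sum_{j\geq1}2^{-j}\mathsf g(\cdot-y_j),\qquad u:=\log(1+e^v).
\]
Then $v\in L^1$, $v\leq0$ and $\Delta v\geq-1$. The function $s\mapsto\log(1+e^s)$ is convex, with derivative in $(0,1)$. Applying the chain rule to mollifications of $v$ and passing to the limit, we get $\Delta u\geq-1$. As $0\leq u\leq\log2$, Theorem \ref{thm:family} applies with $A=1$ and $\lambda=1/16$. It provides a minimizer with bounded energy density and pressure
\[
p=-\frac1{512}\big(1+e^{v(x_1,x_2)}\big)^2+\text{const}.
\]
Since $v\leq2^{-j}\mathsf g(\cdot-y_j)$ for all $j$, the essential infimum of $e^v$ is zero on every open set. A continuous representative of $e^v$ on an open set would then vanish identically, whereas $e^v>0$ a.e. This proves (i) for $d=2$.

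Still for $d=2$, (ii) follows from (i) by Demengel's theorem, and the second half of (iii) follows by Morrey's embedding. The first half of (iii) is a consequence of \eqref{eq:main}. If $d>2$, the failure of one of these properties on an open box would give the same failure in two dimensions, after integration against a test function of $(x_3,\dots,x_d)$.
\end{proof}

The last proof uses the convergence of the pressures as $T\to0$. The small-noise limit is the subject of \cite{BM20}; we include the short argument needed for our data.

\begin{proof}[Proof of Corollary \ref{cor:short}]
Let $m_T$ be the value of \eqref{IP} with noise $T$ and datum $\gamma^T$, where $\gamma^0=\gamma$, and let $p$ be the pressure for $T=0$. If $Q_{0,1}=\gamma$, denote by $Q^T$ the law of $X+\sqrt TB$, with $X\sim Q$ independent of $B$. Its endpoint law is $\gamma^T$. By the Cameron-Martin formula and the convexity of the entropy, applied conditionally on $X_0$, we have $\act_T(Q^T)\leq\act_0(Q)$. This operation preserves incompressibility, so $m_T\leq m_0$. In particular \eqref{hyp} holds and the right-hand side of \eqref{eq:main} is bounded.

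As $T\to0$, the optimal pairs $(\sigma^T,b^T\sigma^T)$ converge weakly along subsequences to incompressible flows for $T=0$ and the datum $\gamma$. Since $\act$ is lower semicontinuous, $m_T\to m_0$.

By \eqref{eq:main} and the Poincar\'e inequality, $(p^T)$ is bounded in $L^1_{loc}$. Let $\tilde p$ be a limit point in the sense of distributions as $T\to0$. If $Q$ is a competitor for $\gamma$ with smooth compression $\varphi$, then $Q^T$ is a competitor for $\gamma^T$ with compression $\varphi^T(t,\cdot)=\mathsf h_{Tt}*\varphi(t,\cdot)$. Therefore
\[
\act_0(Q)\geq\act_T(Q^T)\geq m_T+\iint p^T\varphi^T .
\]
The functions $\varphi^T$ converge uniformly to $\varphi$ and have the same support in time, so in the limit $\act_0(Q)\geq m_0+\tilde p(\varphi)$. By Theorem \ref{thm:sobolev}-(i), $\nabla\tilde p=\nabla p$. Hence $\nabla p^T\to\nabla p$ in the sense of distributions. The two quantities in the statement are lower semicontinuous for this convergence, and by Corollary \ref{cor:counter} they are infinite for $p$.
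\end{proof}

\end{document}
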